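\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{result}[theorem]{Result}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\OM}{\Omega}
\newcommand{\D}{\mathbb{D}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bdy}{\partial}
\newcommand{\clos}[1]{\overline{#1}}
\newcommand{\koba}{\mathsf{k}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title[Extension of biholomorphisms]{Extension of biholomorphisms at points of finite type, without pseudoconvexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

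\begin{abstract}
We ask at which boundary points a biholomorphism between two arbitrary bounded domains in $\C^n$ with $\mathcal C^\infty$ boundaries must extend. We prove that it extends as a $\mathcal C^\infty$ diffeomorphism near every point of finite D'Angelo type. Neither domain is assumed to be pseudoconvex, even locally, and nothing beyond smoothness is assumed about the second domain or about the rest of the first boundary. In particular, Fefferman's mapping theorem holds as soon as one of the two domains is of finite type. We also show that a proper holomorphic map between arbitrary smoothly bounded domains distorts the boundary distance by at most a power, and that it is H\"older continuous if the target is of finite type.
\end{abstract}

\maketitle

\section{Introduction and statement of the results}\label{S:intro}

Let $\OM\subset\C^n$ be a bounded domain with Kobayashi distance $\koba_\OM$. For $x\in\bdy\OM$, $o\in\OM$ and $R>0$, Abate's small and big horospheres \cite{Abate} are
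\begin{align*}
H^s_o(x,R)&=\Big\{z\in\OM:\limsup_{w\to x}\big(\koba_\OM(z,w)-\koba_\OM(o,w)\big)<\tfrac12\log R\Big\},\\
H^b_o(x,R)&=\Big\{z\in\OM:\liminf_{w\to x}\big(\koba_\OM(z,w)-\koba_\OM(o,w)\big)<\tfrac12\log R\Big\}.
\end{align*}
The limits are taken in the Euclidean topology. So the question whether a biholomorphism carries horospheres to horospheres is tied to its boundary behaviour. Chandel--Mandal \cite{CM} used this link to extend biholomorphisms homeomorphically, under hypotheses on the horospheres of both domains. Their theorem also requires the Kobayashi distances to be complete, which forces pseudoconvexity. Even real-analytic pseudoconvex domains need not be Gromov hyperbolic \cite{Edigarian}, so the usual way of verifying such hypotheses has a limited range.

Behind these results lies a classical problem. We call a domain \emph{smoothly bounded} if it is bounded and has $\mathcal C^\infty$ boundary, and we take $n\ge2$ throughout.
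\begin{itemize}
\item[$(*)$] Let $F:\OM_1\to\OM_2$ be a biholomorphism between smoothly bounded domains in $\C^n$. Near which points of $\bdy\OM_1$ does $F$ extend continuously, or smoothly?
\end{itemize}

Fefferman \cite{Fefferman} proved smooth extension for strongly pseudoconvex domains. The work of Bell--Ligocka \cite{BL}, Bell \cite{Bell81} and Catlin \cite{Catlin} gives the same for pseudoconvex domains of finite type. Bell \cite{Bell84} localized this: if the domains are pseudoconvex, then $F$ is smooth near each point of finite type. These proofs rest on the regularity of the Bergman projection, which can fail badly without pseudoconvexity \cite{Barrett}.

For general domains that are not pseudoconvex, the known results need analyticity or some regularity of $F$ in advance. Diederich--Pinchuk settled the problem for two real-analytic boundaries in $\C^2$ \cite{DP95}, and for two real-analytic boundaries in $\C^n$ when $F$ is assumed continuous on the closure \cite{DP03}. Shafikov \cite{Shafikov} treated a real-analytic source and a real-algebraic target. Lempert \cite{Lempert86} obtained smoothness for $\mathcal C^\infty$ boundaries under an a priori H\"older hypothesis. See \cite{PSS} for a survey.

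Recall that $q\in\bdy\OM$ is of \emph{finite type} \cite{DAngelo} if there is a $T$ such that
\[
\operatorname{ord}_0(r\circ\gamma)\le T\operatorname{ord}_0(\gamma-q)
\]
for all nonconstant holomorphic germs $\gamma:(\C,0)\to(\C^n,q)$, where $r$ is a defining function. This condition does not restrict the sign of the Levi form. Our main result is the following.

\begin{theorem}\label{T:main}
Let $F:\OM_1\to\OM_2$ be a biholomorphism between smoothly bounded domains in $\C^n$, and let $q\in\bdy\OM_1$ be a point of finite type. Then $F$ extends to a $\mathcal C^\infty$ diffeomorphism from a neighbourhood of $q$ in $\clos{\OM}_1$ onto a relatively open subset of $\clos{\OM}_2$.
\end{theorem}

\noindent The only hypothesis concerns one point of one domain. In particular, the continuity of $F$ at $q$ and the finite type of the image point are conclusions.

\begin{corollary}\label{C:global}
Let $F:\OM_1\to\OM_2$ be a biholomorphism between smoothly bounded domains in $\C^n$.
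\begin{itemize}
\item[$(a)$] If every point of $\bdy\OM_1$ is of finite type, then $F$ extends to a $\mathcal C^\infty$ diffeomorphism of $\clos\OM_1$ onto $\clos\OM_2$. Thus finite type is a biholomorphic invariant among all smoothly bounded domains.
\item[$(b)$] If $q\in\bdy\OM_1$ is of finite type, then for all $o\in\OM_1$ and $R>0$ the map $F$ carries $H^s_o(q,R)$ onto $H^s_{F(o)}(F(q),R)$ and $H^b_o(q,R)$ onto $H^b_{F(o)}(F(q),R)$.
\end{itemize}
\end{corollary}

The first part of the proof also applies to branched maps.

\begin{theorem}\label{T:proper}
Let $f:\OM\to\OM'$ be a proper holomorphic map between smoothly bounded domains in $\C^n$. There are $C,\eta>0$ such that
\begin{equation}\label{E:dist}
C^{-1}\operatorname{dist}(x,\bdy\OM)^{1/\eta}\le\operatorname{dist}(f(x),\bdy\OM')\le C\operatorname{dist}(x,\bdy\OM)^{\eta}\qquad\forall x\in\OM.
\end{equation}
If every point of $\bdy\OM'$ is of finite type, then $f$ is H\"older continuous on $\clos\OM$.
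\end{theorem}

\noindent For pseudoconvex domains, \eqref{E:dist} comes from the exhaustion functions of Diederich--Forn{\ae}ss \cite{DF77}; see \cite{Range}. Combining it with an estimate for analytic discs to get H\"older continuity is also classical \cite{DF79}. In our setting there are no such exhaustion functions, and we use the boundary distance of the envelope of holomorphy instead.

Let us describe the rest of the proof of Theorem~\ref{T:main}. The map $f=F^{-1}$ is H\"older continuous near the cluster set of $F$ at $q$. We show that this prevents the Levi determinant of $\bdy\OM_2$ from vanishing to infinite order there. Hence, on almost every transversal complex line, $f$ is smooth at all but countably many boundary points. A reflection on these lines controls the normal components of the holomorphic vector fields that form the columns of $(f')^{-1}$. The derivatives of these fields then have long integral curves close to the boundary. Finite type forces $f$ to be almost constant on such curves, and this raises the H\"older exponent of $f$ by a fixed amount.

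Reflection of the conormal lift of a map goes back to Nirenberg--Webster--Yang \cite{NWY} and Lempert \cite{Lempert81, Lempert86}. The weight $e^{M|z|^2}$ in Lemma~\ref{L:weight} is borrowed from Kohn \cite{Kohn}.

\begin{remark}
This is not a complete answer to $(*)$. We make no claim at points of infinite type, and for branched maps we do not go beyond Theorem~\ref{T:proper}.
\end{remark}

\section{Preliminaries}\label{S:prelim}

\subsection{Notation}
For a smoothly bounded domain $D$, fix a smooth function $r_D$ on $\C^n$ that is positive exactly on $D$ and equals the signed distance near $\bdy D$. On $D$ it is comparable to the boundary distance. We write $r=r_\OM$ and $r'=r_{\OM'}$. The inner unit normal at $p\in\bdy D$ is $\nu(p)\in\C^n$.

A vector $Z\in\C^n$ acts on functions by $Zu=\sum Z_j\,\partial u/\partial z_j$. For a constant vector $v$ we write this operator as $\partial_v$. The array of all holomorphic derivatives of order $j$ is $\nabla^j$. The symbol $\lesssim$ denotes an inequality up to a constant factor.

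We use two standard facts. The first is the theorem of Hardy--Littlewood: for $a>0$ not an integer, a holomorphic function $u$ is of class $\mathcal C^a$ up to an open piece of the boundary if and only if, locally, $|\nabla^ku|\lesssim r^{a-k}$ for some integer $k>a$. In that case $|\nabla^ju|\lesssim1+r^{a-j}$ for every $j$. The second is the \emph{interpolation inequality}: if $u$ ranges over a bounded subset of $\mathcal C^\infty(\D)$ and $|u|\le t\le1$, then each derivative of $u$ at $0$ is $O(t^{1-\epsilon})$, for every $\epsilon>0$.

\subsection{Envelopes of holomorphy}
Let $\widehat D$ be the envelope of holomorphy of $D$. It is a Stein Riemann domain over $\C^n$ that contains $D$. Holomorphic functions on $D$ extend to $\widehat D$ with the same supremum; see \cite[Chapter~V]{Hormander}. For $x\in D$, let $d_D(x)$ be the radius of the largest schlicht ball in $\widehat D$ centred at $x$. Then $d_D\ge\operatorname{dist}(\cdot,\bdy D)$. Moreover, $d_D(x)\ge s$ if all segments of length less than $s$ issuing from $x$ lift to $\widehat D$.

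\begin{result}[continuity principle]\label{R:cont}
Let $S$ be the closure of a relatively compact open set in an open Riemann surface. Let $\varphi:S\to D$ and $v:S\to\C^n$ be continuous, and holomorphic in the interior. If the segment $\varphi(\zeta)+[0,1]v(\zeta)$ lifts to $\widehat D$, starting from $\varphi(\zeta)$, for every $\zeta\in\bdy S$, then it does so for every $\zeta\in S$.
\end{result}

\noindent Indeed, the lifts of the maps $\varphi+tv$ stay in the holomorphic hull of the union of the lifted boundary segments, and this hull is compact.

\subsection{Results regarding finite type}
Let $\mathcal O_n$ be the ring of holomorphic germs at $0\in\C^n$, with maximal ideal $\mathfrak m$.

\begin{result}[D'Angelo \cite{DAngelo}]\label{R:DA}
$(a)$ The points of finite type form an open subset of any smooth real hypersurface.

$(b)$ Let $I\subset\mathfrak m$ be an ideal and $T$ a positive integer. Suppose that for every nonconstant germ $\gamma:(\C,0)\to(\C^n,0)$ some $g\in I$ satisfies $\operatorname{ord}_0(g\circ\gamma)\le T\operatorname{ord}_0\gamma$. Then $\dim\mathcal O_n/I\le T^n$.
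\end{result}

\begin{result}[Bell \cite{Bell88}; see also Bell--Catlin \cite{BC88}]\label{R:Bell}
A CR homeomorphism between $\mathcal C^\infty$ pseudoconvex hypersurfaces of finite type in $\C^n$ is of class $\mathcal C^\infty$.
\end{result}

\section{General results about proper maps}\label{S:proper}

In this section we prove Theorem~\ref{T:proper}. For a smoothly bounded domain $D$, fix a small $c_0>0$ with the following property. If $p\in\bdy D$, $z\in D\cap B(p,c_0)$, $|v|\le c_0$, and the real angle between $v$ and $\nu(p)$ is at most $5\pi/12$, then $z+v\in D$.

\begin{lemma}\label{L:push}
Let $\varphi:S\to D\cap B(p,c_0)$ be as in Result~\ref{R:cont}, with $p\in\bdy D$. Let $g:S\to\C$ be continuous and holomorphic in the interior, with $|g|\le c_0/2$ and $g(\zeta_0)=0$. Let $s>0$. Suppose that at each point of $\bdy S$ one of the following holds:
\begin{itemize}
\item[$(i)$] $|g|\ge s$ and $|\arg g|\le3\pi/8$;
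\item[$(ii)$] $d_D\circ\varphi>|g|+s$.
\end{itemize}
Then $d_D(\varphi(\zeta_0))\ge s/10$.
\end{lemma}

\begin{proof}
Take $v=g\,\nu(p)+u$, where $u$ is a constant vector with $|u|\le s/10$. In case $(i)$ the segment $\varphi+[0,1]v$ lies in $D$. In case $(ii)$ it lifts to a schlicht ball. By Result~\ref{R:cont}, the segment $\varphi(\zeta_0)+[0,1]u$ lifts for every such $u$.
\end{proof}

\begin{proposition}\label{P:dist}
Every proper holomorphic map $f:\OM\to\OM'$ between smoothly bounded domains in $\C^n$ satisfies \eqref{E:dist}.
\end{proposition}

\begin{proof}
Let $(D,D')$ be $(\OM,\OM')$ or $(\OM',\OM)$, and let $\Gamma\subset D\times D'$ be the graph of $f$ or its transpose. The projection $\Gamma\to D$ is a finite branched covering, say with $m$ sheets. Each coordinate of the points $y$ with $(x,y)\in\Gamma$ is a root of a monic polynomial of degree $m$ whose coefficients are bounded holomorphic functions of $x\in D$. Put
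\[
\mu(x)=\min\{d_{D'}(y):(x,y)\in\Gamma\}.
\]

\noindent{\bf Claim.} There is a $C_1$ such that $\mu\gtrsim r_D^{C_1}$.
\smallskip

It suffices to consider $x$ near $\bdy D$. Roots depend on coefficients in a H\"older manner, with exponent $1/m$. So we can fix a small $\theta>0$ such that each connected subset of $\Gamma$ lying over a ball $B(z,\theta r_D(z))$ projects to a set of diameter less than $c_0/4$ in $D'$. Here $c_0$ is the constant of $D'$.

Let $x_0=x,x_1,\dots$ be the points of the inner normal through $x$ with $r_D(x_{j+1})=(1+\theta/2)r_D(x_j)$. Let $B_j=B(x_j,\theta r_D(x_j)/16)$. Suppose that $\mu\ge s_1$ on $B_{j+1}$, with $s_1\le1$. Take $z\in B_j$ and $(z,y)\in\Gamma$. The closed disc
\[
\{z+\zeta(x_{j+1}-z):|\zeta|\le1\}
\]
lies in $B(z,\theta r_D(z))$, and a boundary arc $|\zeta-1|\le\ell$, with $\ell>0$ fixed, lies in $B_{j+1}$. Normalize the curve in $\Gamma$ lying over a slightly larger disc. Let $S$ be the part over the closed disc of a component through $(z,y)$, and let $\varphi:S\to D'$ be the projection.

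If $\operatorname{dist}(y,\bdy D')\ge c_0/2$, then $d_{D'}(y)\gtrsim s_1$ trivially. Otherwise $\varphi(S)\subset B(p,c_0)$ for some $p\in\bdy D'$. On the unit circle, $-\zeta/(1-\zeta)^2=|1-\zeta|^{-2}\ge1/4$. So, for a fixed small $\omega>0$, the function
\[
g_0(\zeta)=\frac{-\zeta}{(1+\omega-\zeta)^2}
\]
satisfies $|g_0|\ge1/5$ and $|\arg g_0|\le3\pi/8$ on the rest of the circle, where $|\zeta-1|\ge\ell$. Apply Lemma~\ref{L:push} with $g=\epsilon_0s_1g_0$ and $s=\epsilon_0s_1/5$. If the constant $\epsilon_0$ is small, then $(ii)$ holds over the arc and $(i)$ holds elsewhere. Thus $\mu\ge c_1s_1$ on $B_j$, with $c_1>0$ fixed.

After $O(\log(1/r_D(x)))$ steps, $B_j$ lies in a fixed compact subset of $D$, on which $\mu$ is bounded below. The claim follows.\hfill$\blacktriangleleft$
\smallskip

Now take $(x,y)\in\Gamma$. Write $\delta=\operatorname{dist}(y,\bdy D')$ and $d=d_{D'}(y)$, so that $d\gtrsim r_D(x)^{C_1}$. If $\delta\ge d/2$, then $\delta\gtrsim r_D(x)^{C_1}$.

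Suppose that $\delta<d/2$. The other projection $\Gamma\to D'$ has, say, $m'$ sheets. The coefficients of its monic polynomials extend boundedly to the schlicht ball of radius $d$ about $y$. Hence they vary by $O(\delta/d)$ along the segment from $y$ to a nearest point of $\bdy D'$. A continuous lift of this segment to $D$, starting at $x$, therefore has diameter $O((\delta/d)^{1/m'})$. It tends to $\bdy D$, by properness. So $r_D(x)^{m'}\lesssim\delta/d$.

In both cases $\delta\gtrsim r_D(x)^{C_1+m'}$. The two choices of $(D,D')$ give the two halves of \eqref{E:dist}.
\end{proof}

The next lemma is a quantitative form of D'Angelo's openness theorem, and its proof uses his decomposition of a defining function.

\begin{lemma}\label{L:discs}
Let $\OM'$ be smoothly bounded and let $q\in\bdy\OM'$ be of finite type. There are $\rho_0,\beta>0$ such that every holomorphic $\varphi:\D\to\OM'$ with $|\varphi(0)-q|<\rho_0$ and $r'\circ\varphi\le t$ satisfies $|\varphi'(0)|\lesssim t^\beta$.
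\end{lemma}

\begin{proof}
Let $T$ be an integer bounding the type at $q$, and put $K=T^n$ and $N=2K$. Let $P_z$ be the Taylor polynomial of degree $N$ of $r'(z+\cdot)-r'(z)$.

Any real polynomial $P$ of degree at most $N$ with $P(0)=0$ can be written as $2\re h+\re\sum_{1\le|\alpha|\le N}z^\alpha\clos{g_\alpha}$. Here $h$ and the $g_\alpha$ are holomorphic polynomials that vanish at $0$ and depend continuously on $P$. With $A_\alpha=(z^\alpha+g_\alpha)/2$ and $B_\alpha=(z^\alpha-g_\alpha)/2$, this reads
\[
P=2\re h+|A|^2-|B|^2.
\]
For a unitary matrix $U$, let $I(P,U)\subset\mathcal O_n$ be generated by $h$ and the components of $A-UB$.

For $P=P_q$ we have $|r'(q+z)|\lesssim|h|+|A-UB|+|z|^{N+1}$. So Result~\ref{R:DA}$(b)$ gives $\dim\mathcal O_n/I(P_q,U)\le K$ for every $U$. By Nakayama's lemma, $\dim\mathcal O_n/I\le K$ is equivalent to $\dim\mathcal O_n/(I+\mathfrak m^{K+1})\le K$, which is an open condition on the generators. The unitary group is compact. Hence the same bound holds for all $U$ and all $P$ in a closed ball $\mathcal P$ about $P_q$.

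Let $P\in\mathcal P$, and let $\gamma$ be a holomorphic germ with $\gamma(0)=0$ such that the $N$-jet $j^N(P\circ\gamma)$ vanishes. Then $h\circ\gamma=O(\zeta^{N+1})$. Also, the Taylor coefficients $a_i$ of $A\circ\gamma$ and $b_i$ of $B\circ\gamma$ satisfy $\langle a_i,a_j\rangle=\langle b_i,b_j\rangle$ for $i,j\le K$. So $(A-UB)\circ\gamma=O(\zeta^{K+1})$ for some unitary $U$. If $\gamma'(0)\ne0$, then $\mathcal O_n/I(P,U)$ maps onto $\C[\zeta]/(\zeta^{K+1})$, which is impossible. Hence $\gamma'(0)=0$.

The \L ojasiewicz inequality now gives
\[
|\gamma'(0)|\lesssim|j^N(P\circ\gamma)|^{2\beta}
\]
for some $\beta>0$, for $P\in\mathcal P$ and for $\gamma$ in any fixed ball of polynomial curves of degree at most $N$ with $\gamma(0)=0$. Apply this to $P=P_{\varphi(0)}$ and the Taylor polynomial $\gamma$ of $\varphi-\varphi(0)$. The interpolation inequality, applied to $r'\circ\varphi$, gives $|j^N(P\circ\gamma)|\lesssim t^{1/2}$.
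\end{proof}

\begin{proposition}\label{P:holder}
Let $f:\OM\to\OM'$ be a proper holomorphic map between smoothly bounded domains in $\C^n$, and let $q\in\bdy\OM'$ be of finite type. Put $W_\rho=\{x\in\OM:|f(x)-q|<\rho\}$. There are $\rho_0>0$ and $c\in(0,1)$ with the following properties.
\begin{itemize}
\item[$(a)$] If $\varphi:\D\to\OM$ is holomorphic, $\varphi(0)\in W_{\rho_0}$ and $r\circ\varphi\le t$, then
\begin{equation}\label{E:disc}
|(f\circ\varphi)'(0)|\lesssim t^c.
\end{equation}
\item[$(b)$] For each $\rho<\rho_0$ there is an $s>0$ such that $|f(y)-f(x)|\lesssim|y-x|^c$ whenever $x\in W_\rho$, $y\in\OM$ and $|y-x|<s$.
\end{itemize}
\end{proposition}

\begin{proof}
By Proposition~\ref{P:dist}, $r'\circ f\circ\varphi\lesssim t^\eta$. So $(a)$ follows from Lemma~\ref{L:discs}. Affine discs then give $|f'|\lesssim r^{c-1}$ on $W_{\rho_0}$. Two nearby points $x,y\in\OM$ are joined by a path along which $\int r^{c-1}|dz|\lesssim|y-x|^c$: go inward by a multiple of $|y-x|$, go across, and come back. If $x\in W_\rho$ and $s$ is small, this bound prevents the path from leaving $W_{\rho_0}$. This proves $(b)$.
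\end{proof}

\begin{proof}[The proof of Theorem~\ref{T:proper}]
The first assertion is Proposition~\ref{P:dist}. For the second, cover $\bdy\OM'$ by finitely many of the balls $B(q,\rho_0/2)$ given by Proposition~\ref{P:holder}.
\end{proof}

\section{Reflection along transversal lines}\label{S:reflect}

From now on $F$ and $q$ are as in Theorem~\ref{T:main}, and we put
\[
\OM=\OM_2,\qquad\OM'=\OM_1,\qquad f=F^{-1}:\OM\to\OM',\qquad Y=(f')^{-1}.
\]
Take $\rho_0$ and $c$ from Proposition~\ref{P:holder}. After decreasing them, we may assume that $c$ is irrational and that every point of $\bdy\OM'\cap B(q,\rho_0)$ is of finite type. Let
\[
\Sigma=\bdy\OM\cap\bigcup_{\rho<\rho_0}\clos{W_\rho}.
\]
By Proposition~\ref{P:holder}$(b)$, the set $\Sigma$ is open in $\bdy\OM$, and $f$ is of class $\mathcal C^c$ on $\clos\OM$ near each of its points. We say that an estimate holds \emph{near $\Sigma$} if it holds in $\OM$ near each point of $\Sigma$. It then holds uniformly on each $W_\rho$ with $\rho<\rho_0$.

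\begin{lemma}\label{L:growth}
Near $\Sigma$ we have $|\nabla^jY|\lesssim r^{-3/2-j}$ for every $j\ge0$.
\end{lemma}

\begin{proof}
Let $x=p+2t\nu(p)$, with $p$ in a compact subset of $\Sigma$ and $t$ small. Put
\[
S=\{\zeta:|\zeta|\le\rho,\ |\arg\zeta|\le5\pi/12\},\qquad\varphi(\zeta)=f\big(p+(t+\zeta)\nu(p)\big).
\]
For a small fixed $\rho$, the map $\varphi$ is defined on $S$ and takes values in $\OM'\cap B(f(p),c_0)$. Let $g(\zeta)=\epsilon_0(t^{3/2}-\zeta^{3/2})$ and $s=\epsilon_0t^{3/2}$. On the two rays of $\bdy S$ the argument of $-\zeta^{3/2}$ is $\pm3\pi/8$, so condition $(i)$ of Lemma~\ref{L:push} holds. The circular arc is mapped into a fixed compact subset of $\OM'$, so $(ii)$ holds on it if $\epsilon_0$ is small. Since $g(t)=0$, we get $d_{\OM'}(f(x))\gtrsim t^{3/2}$.

The map $F$ extends boundedly to $\widehat{\OM'}$. Therefore $|Y(x)|=|F'(f(x))|\lesssim t^{-3/2}$. Cauchy's estimates give the rest.
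\end{proof}

Let $\Lambda$ be the determinant of the Levi form of $\bdy\OM$. It is a smooth function on $\bdy\OM$.

\begin{lemma}\label{L:regular}
If $p\in\Sigma$ and $\Lambda(p)\ne0$, then $f$ and $Y$ are smooth up to the boundary near $p$, and there $r'\circ f=\lambda r$ with $\lambda$ smooth and positive.
\end{lemma}

\begin{proof}
If the Levi form has a negative eigenvalue at $p$, then $f$ and $Y$ extend holomorphically across $p$, by Levi's theorem.

Otherwise $p$ is strongly pseudoconvex, and hence of finite type. Proposition~\ref{P:holder}$(b)$, applied to $F$ and $p$, shows that $F$ is continuous up to the boundary near $f(p)$. So $f$ is a homeomorphism between neighbourhoods of $p$ in $\clos\OM$ and of $f(p)$ in $\clos{\OM'}$. For a small ball $B$ about $p$, the pseudoconvex open set $f(\OM\cap B)$ thus coincides with $\OM'$ near $f(p)$. Hence $\bdy\OM'$ is pseudoconvex there. By Result~\ref{R:Bell}, $f$ and $F$ have smooth boundary values, and so they are smooth up to the boundary.

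In both cases $f$ is a local diffeomorphism that respects the boundaries and their sides. This gives the last assertion.
\end{proof}

So far $\bdy\OM$ could be Levi flat on a large part of $\Sigma$. The next lemma excludes this. It uses an approximate version of the foliation by Levi null leaves; cf.\ \cite{Freeman}.

\begin{lemma}\label{L:nonflat}
The function $\Lambda$ does not vanish to infinite order at any point of $\Sigma$.
\end{lemma}

\begin{proof}
Suppose that it does at $p$. Let $L_1,\dots,L_{n-1}$ be a local frame of $T^{1,0}\bdy\OM$. Consider the Levi matrix as a Hermitian matrix of formal power series at $p$. Its rank $\ell$ over the field of fractions is less than $n-1$. After reordering the frame, the leading principal minor $\Delta$ of size $\ell$ is not flat at $p$, while all minors of size $\ell+1$ are flat. (Put $\Delta=1$ if $\ell=0$.) For small $t>0$, choose $p_t\in\bdy\OM$ with $|p_t-p|\le t$ and $|\Delta(p_t)|\ge t^{\kappa_0}$, where $\kappa_0$ is fixed. Below, $O(t^\infty)$ means $O(t^N)$ for every $N$, together with all derivatives.

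Near $p_t$, let $\mathcal N\subset T^{1,0}\bdy\OM$ be the Levi-orthogonal complement of $L_1,\dots,L_\ell$. If $\kappa$ is fixed and large, then on $\bdy\OM\cap B(p_t,3t^\kappa)$ this is a complex subbundle of rank $n-1-\ell\ge1$. It varies there by $o(1)$, and its derivatives of order $j$ are $O(t^{-\kappa j})$. Fix a unit section $L$ of $\mathcal N$ with the same bounds on its derivatives.
\smallskip

\noindent{\bf Claim.} For $x\in\bdy\OM\cap B(p_t,t^\kappa)$ there is a holomorphic $\gamma_x:\D\to\C^n$ with $\gamma_x(0)=x$, $\gamma_x'(0)=c_1t^\kappa L(x)$ and $r\circ\gamma_x=O(t^\infty)$, uniformly in $x$. Here $c_1>0$ is fixed.
\smallskip

The Levi form pairs $\mathcal N$ with $T^{1,0}\bdy\OM$ through minors of size $\ell+1$ divided by $\Delta$. These are $O(t^\infty)$. Identify $\mathcal N$ with a real distribution, and let $\vartheta$ be a real $1$-form on $\bdy\OM$ defining the complex tangent bundle. Let $V,V'$ be sections of $\mathcal N$ whose derivatives are bounded by powers of $1/t$. Then $\vartheta(V)=0$, and $\iota_Vd\vartheta$ is a multiple of $\vartheta$ up to $O(t^\infty)$; likewise for $V'$. The identity $\iota_{[V,V']}=[\mathcal L_V,\iota_{V'}]$ shows that $[V,V']$ has these two properties up to $O(t^\infty)$. Since $|\Delta|\gtrsim t^{\kappa_0}$, the bracket $[V,V']$ lies in $\mathcal N$ up to $O(t^\infty)$.

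Choose the real frame of $\mathcal N$ that projects orthogonally onto the coordinate fields of the linear space $\mathcal N_x$. Its brackets project to zero, so they are $O(t^\infty)$. Compose the flows of these fields, starting from $x$. By Gronwall's inequality on the scale $t^\kappa$, we obtain a graph over a ball of radius $2c_1t^\kappa$ in $\mathcal N_x$ that lies in $\bdy\OM$ and whose tangent planes differ from $\mathcal N$ by $O(t^\infty)$. The planes of $\mathcal N$ are complex, so the graphing map $u$ satisfies $\bar\partial u=O(t^\infty)$. Restrict $u$ to the line $\C L(x)$, and subtract a Cauchy transform of $\bar\partial u$ and an affine map, both $O(t^\infty)$. This gives $\gamma_x$.\hfill$\blacktriangleleft$
\smallskip

Let $\nu=\nu(p_t)$ and let $N$ be large. For small $t$, the disc $\gamma_x+t^N\nu$ lies in $\OM$, and $r\le2t^N$ on it. By \eqref{E:disc},
\begin{equation}\label{E:null}
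|f'(x+t^N\nu)L(x)|\lesssim t^{cN-\kappa}.
\end{equation}
Consider the slice $G=\{w\in\C:|w|<t^{\kappa+1},\ p_t+w\nu\in\OM\}$. After rescaling, it tends to a half-disc. Let $\Gamma$ be the part of $\bdy G$ that corresponds to $\bdy\OM$. The Taylor series at $0$ of a smooth function on the curve $\Gamma$ can be written as a power series in $w$. So there is a holomorphic polynomial $\widetilde L$ with $|\widetilde L(w)-L(p_t+w\nu)|\lesssim t^{2N}$ on $\Gamma$, and $\widetilde L=L(p_t)+O(t)$ on $G$. The map
\[
\Phi(w)=f'\big(p_t+(w+t^N)\nu\big)\widetilde L(w)
\]
is holomorphic near $\clos G$. By \eqref{E:null}, $|\Phi|\lesssim t^{cN-\kappa}$ on $\Gamma$. On the rest of $\bdy G$ we have $|\Phi|\lesssim1/r(p_t+w\nu)$, and the logarithm of this bound is integrable. At $w_0=t^{\kappa+1}/2$, the arc $\Gamma$ has harmonic measure at least some fixed $c_2>0$. Subharmonicity of $\log|\Phi|$ gives
\[
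|\Phi(w_0)|\lesssim t^{c_2(cN-\kappa)-\kappa-1}.
\]
But Lemma~\ref{L:growth} gives $|\Phi(w_0)|\gtrsim t^{3(\kappa+1)/2}$. For $N$ large, these bounds contradict each other as $t\to0$.
\end{proof}

Fix $p\in\Sigma$ and a basis $e_1,\dots,e_n$ of $\C^n$ with $\partial_{e_l}r'(f(p))=1$ for all $l$. Consider the holomorphic vector fields $Y_l=Ye_l$ on $\OM$. Call $v\in\C^n$ \emph{transversal} if $\partial_vr(p)\ne0$. For such a $v$, the boundary is noncharacteristic for $\clos{\partial_v}$ near $p$. By Borel's lemma, there is a smooth $(1,0)$-form
\[
A=\partial r+rB
\]
near $p$, with $B$ smooth, such that $\clos{\partial_v}A$ vanishes to infinite order on $\bdy\OM$. Put $\xi_l=A(Y_l)$.

\begin{proposition}\label{P:reflect}
Suppose that $f$ is of class $\mathcal C^a$ up to $\Sigma$, where $a\ge c$ is not an integer. Then, in $\OM$ near $p$,
\[
|\partial_v^j\xi_l|\lesssim1+r^{a-j}\quad(j\ge0),\qquad\max_l|\xi_l|\gtrsim1.
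\]
\end{proposition}

\begin{proof}
By Lemma~\ref{L:nonflat}, at each zero of $\Lambda$ near $p$ some derivative of $\Lambda$ vanishes and has nonzero differential. So $\{\Lambda=0\}$ is covered by countably many manifolds of real dimension $2n-2$. This is also the dimension of the space of complex lines parallel to $v$. By Sard's theorem, almost every such line meets $\{\Lambda=0\}$ in a countable set near $p$. Since $\xi_l$ is smooth inside $\OM$, it suffices to prove the estimates uniformly on these lines.

Parametrize a one-sided neighbourhood of the boundary curve of such a slice conformally by the upper half-disc. We can do so with uniform $\mathcal C^\infty$ bounds on the parametrization and its inverse up to the real interval. Let $E$ be the closed countable subset of the interval where $\Lambda=0$. We shrink the half-disc by a fixed factor whenever necessary.

At real points outside $E$, Lemma~\ref{L:regular} gives
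\[
(\partial_{e_l}r')\circ f=Y_l(r'\circ f)=\lambda\,\xi_l,\qquad\lambda>0.
\]
The function $\arg(\partial_{e_l}r')\circ f$ is of class $\mathcal C^a$ on the whole interval. By Privalov's theorem, it is the real part there of a holomorphic function $\Theta_l$ of class $\mathcal C^a$. Put
\[
h_l=\xi_l\,e^{-i\Theta_l}.
\]
Then $h_l>0$ at real points outside $E$, and $|h_l(w)|\lesssim(\im w)^{-3/2}$ by Lemma~\ref{L:growth}. Moreover, $\bar\partial h_l$ vanishes to infinite order on the interval. This is because $\clos{\partial_v}A$ does, and all derivatives of $Y_l$ and $\Theta_l$ grow polynomially.

Extend $\bar\partial h_l$ to the lower half-disc by the rule $\phi(\bar w)=\clos{\phi(w)}$, cut it off symmetrically, and take its Cauchy transform $u$. This function is smooth and is real on the real axis. By Schwarz reflection, $h_l-u$ extends holomorphically to the disc minus $E$, with the bound $O(|\im w|^{-3/2})$.

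By this bound, an isolated singularity is at most a simple pole. (If it is at $0$, multiply by $(w^2-\epsilon^2)^2$ and integrate over $|w|=\epsilon$ to estimate the Laurent coefficients.) A simple pole would make $h_l$ change sign on the real axis. So all isolated singularities are removable. A nonempty closed countable set has an isolated point, so there are no singularities at all. The same factor, with $\epsilon$ fixed, bounds $h_l-u$ uniformly on a smaller disc.

Thus $h_l$ is smooth up to the interval, with uniform bounds. The first estimate follows, since $\xi_l=h_le^{i\Theta_l}$ and $e^{i\Theta_l}$ is holomorphic and of class $\mathcal C^a$.

For the second estimate, write $f'v=\sum\alpha_le_l$, with $|\alpha_l|\lesssim r^{c-1}$. Then $v=\sum\alpha_lY_l$, so $A(v)=\sum\alpha_l\xi_l$. As $|A(v)|\gtrsim1$, we get
\[
\max_l|h_l(s+it)|\gtrsim t^{1-c}.
\]
On the real interval we have $h_l\ge0$ and $\bar\partial h_l=0$. Hence $|dh_l(s)|^2\lesssim h_l(s)$, and Taylor's formula gives $|h_l(s+it)|\lesssim h_l(s)+t^2$. Fixing a small $t$, we obtain $\max_lh_l(s)\gtrsim1$. This bound persists in a uniform neighbourhood of the interval.
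\end{proof}

We shall use the proposition through the following identity. With $K_j=\partial_v^jY_l$, Leibniz's rule gives
\begin{equation}\label{E:normal}
K_jr=\partial_v^j\xi_l-rB(K_j)-\sum_{i=1}^j\binom ji(\partial_v^iA)(K_{j-i}).
\end{equation}
Note also that the transversal vectors form an open set. So, for each $k$, finitely many operators $\partial_v^k$ with $v$ transversal span all holomorphic derivatives of order $k$.

\section{The proofs of Theorem~\ref{T:main} and Corollary~\ref{C:global}}\label{S:proof}

In the next two lemmas we assume that $f$ is of class $\mathcal C^a$ up to $\Sigma$, where $a\in\{c,\,3c/2,\,2c,\dots\}$. We put $b=a-c/4$. Neither $a$ nor $b$ is an integer.

\subsection{From $f$ to its inverse Jacobian}

\begin{lemma}\label{L:weight}
Near $\Sigma$ we have $|\nabla^jY|\lesssim1+r^{b-1-j}$ for every $j\ge0$.
\end{lemma}

\begin{proof}
It suffices to treat one integer $j=k\ge a+3$; the other cases follow by integration along normals and by Cauchy's estimates. Fix $\rho<\rho_0$ and put $\chi=\rho^2-|f-q|^2$. Fix $\epsilon>0$ with $\epsilon<c/8$ and $(k+2)\epsilon<1$, and then $m$ with $(b+1)/m\le c\epsilon/2$. For $M>0$ and $\tau\in(0,1)$, consider on $W_\rho$ the function
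\[
\Psi=|\nabla^kY|\;\omega_\tau(r)\;\chi^m\;e^{M|z|^2},\qquad\omega_\tau(t)=t^{k+1-b}\Big(\frac t{t+\tau}\Big)^{b+1}.
\]
By Lemma~\ref{L:growth}, $\Psi$ tends to zero at $\bdy W_\rho$. So it attains its maximum at some point $x$. We shall choose $M$ so that $\Psi(x)$ is bounded independently of $\tau$. Letting $\tau\to0$ then proves the lemma, since $\rho<\rho_0$ is arbitrary.

Put $\delta=r(x)$ and $Q=|\nabla^kY(x)|$. It is enough to reach a contradiction when $\Psi(x)\ge1$ and $\delta$ is smaller than a constant depending on $M$. \emph{The implied constants below are independent of $\tau$, and also of $M$ unless we indicate otherwise.}

From $\Psi(x)\ge1$ and Lemma~\ref{L:growth} we get
\begin{equation}\label{E:lower}
Q\gtrsim_M\delta^{b-1-k},\qquad\chi(x)\ge\delta^{c\epsilon/2}.
\end{equation}
Let $\sigma=\delta^\epsilon$. On $\OM\cap B(x,\sigma)$ the function $\chi$ varies by $O(\delta^{c\epsilon})$. So this set lies in $W_\rho$, and $\chi^me^{M|z|^2}$ varies on it by a factor tending to $1$ as $\delta\to0$. The maximality of $\Psi(x)$ gives
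\[
|\nabla^kY|\lesssim Q\,(\delta/r)^{k+1-b}\qquad\text{on }B(x,\sigma)\cap\{r\ge\delta/2\}.
\]
Integrate along normals from depth $\sigma/4$. At that depth, the derivatives of $Y$ of order at most $k$ are $O(\sigma^{-k-2})$, which is $o(Q\delta^2)$. On the set $G=B(x,\sigma/2)\cap\{\delta/2<r<2\delta\}$ we obtain
\begin{equation}\label{E:onG}
|\nabla^kY|\lesssim Q,\qquad|\nabla^{k-1}Y|\lesssim Q\delta,\qquad|\nabla^jY|\lesssim Q\delta^2\quad(j\le k-2).
\end{equation}

Cover $\bdy\OM\cap\clos{W_\rho}$ by finitely many neighbourhoods, on each of which Proposition~\ref{P:reflect} holds for a finite set of vectors $v$ whose powers $\partial_v^k$ span. Among these finitely many choices, select $v$ and $l$ with $|K_k(x)|\gtrsim Q$. The holomorphic vector fields
\[
X=K_k/Q,\qquad\widetilde X=K_{k-1}/(Q\delta)
\]
are bounded on $G$. By \eqref{E:normal}, \eqref{E:lower}, \eqref{E:onG} and Proposition~\ref{P:reflect}, we have on $G$
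\begin{equation}\label{E:tangent}
Xr=-rB(X)-k\delta\,(\partial_vA)(\widetilde X)+R,\qquad|R|\lesssim_M\delta^{1+c/4}.
\end{equation}
In particular $|Xr|\lesssim\delta$. So the complex integral curve $\varphi$ of $X$ with $\varphi(0)=x$ exists, and stays in $G$, for $|\zeta|<c_1\sigma$, where $c_1>0$ is fixed.

By \eqref{E:tangent} and Cauchy's estimates, the functions $\zeta\mapsto R(\varphi(c_1\sigma\zeta))$ form a bounded subset of $\mathcal C^\infty(\D)$. The interpolation inequality gives
\[
|d(R\circ\varphi)(0)|\lesssim_M\sigma^{-1}\delta^{1+c/8}=o(\delta).
\]
Now compose \eqref{E:tangent} with $\varphi$ and apply $\partial/\partial\bar\zeta$. The left side of \eqref{E:tangent} is $\partial(r\circ\varphi)/\partial\zeta$, while $X\circ\varphi$ and $\widetilde X\circ\varphi$ are holomorphic. Hence, at $\zeta=0$,
\[
|d(r\circ\varphi)|\lesssim\delta,\qquad|\Delta(r\circ\varphi)|\lesssim\delta.
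\]

We estimate the Laplacian of $\log\Psi\circ\varphi$ at $0$, term by term.
\begin{itemize}
\item The function $\log|\nabla^kY|\circ\varphi$ is subharmonic.
\item By the last display, $\Delta\log\omega_\tau(r\circ\varphi)\ge-C$, with $C$ independent of $M$ and $\tau$.
\item By \eqref{E:disc}, $|(f\circ\varphi)'(0)|\lesssim\delta^c/\sigma$. With \eqref{E:lower}, this gives $m\Delta\log(\chi\circ\varphi)=o(1)$.
\item Finally, $M\Delta|\varphi|^2=4M|X(x)|^2\gtrsim M$.
\end{itemize}
If $M$ was chosen large enough, the sum is positive. This contradicts the maximality of $\Psi(x)$.
\end{proof}

\subsection{From the inverse Jacobian back to $f$}

\begin{lemma}\label{L:gain}
The map $f$ is of class $\mathcal C^{a+c/2}$ up to $\Sigma$.
\end{lemma}

\begin{proof}
We work near a point $p\in\Sigma$, with a transversal vector $v$ and an integer $k\ge2a+1$. For $1\le j\le k$ put $b_j=\min(b,j)$. Lemma~\ref{L:weight}, Proposition~\ref{P:reflect} and \eqref{E:normal} give
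\[
|K_j|\lesssim r^{b_j-1-j},\qquad|K_jr|\lesssim r^{b_j-j}.
\]
Let $y\in\OM$ be near $p$ and put $\delta=r(y)$. Where $\delta/2<r<2\delta$, the field $X=\delta^{j+1-b_j}K_j$ satisfies $|X|\lesssim1$ and $|Xr|\lesssim\delta$. So its complex integral curve through $y$ is defined on a disc of fixed radius, and $\delta/2<r<2\delta$ along it.

Apply \eqref{E:disc} to this curve when $j=k$. When $j=k-i$ with $1\le i\le k-1$, apply Cauchy's estimate to $\partial_v^if$ along the curve. We obtain, at $y$,
\[
|K_kf|\lesssim\delta^{\,b+c-1-k},\qquad|K_{k-i}(\partial_v^if)|\lesssim\delta^{\,\min(a,i)+b_{k-i}-1-k}.
\]
Either $i\ge a$ or $k-i\ge a$. Hence
\[
\min(a,i)+b_{k-i}\ge b+\min(b,1)\ge b+3c/4=a+c/2.
\]
Now apply $\partial_v^k$ to the identity $Y_lf=e_l$. This gives $\sum_{i=0}^k\binom kiK_{k-i}(\partial_v^if)=0$. All terms with $i<k$ have just been estimated, so
\begin{equation}\label{E:along}
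|Y_l(\partial_v^kf)|\lesssim r^{\,a+c/2-1-k}\qquad(1\le l\le n).
\end{equation}

By Lemma~\ref{L:weight}, $Y_lr=\xi_l-rB(Y_l)=\xi_l+o(1)$ as $r\to0$. So $\max_l|Y_lr|\gtrsim1$ near $p$, by Proposition~\ref{P:reflect}. Consider the real trajectories of
\[
\dot z=\frac{\sum_l\clos{Y_lr}\;Y_l}{2\sum_l|Y_lr|^2}.
\]
Along them $\dot r=1$ and $|\dot z|\lesssim1+r^{b-1}$. Since $b>0$, a trajectory that starts close enough to $p$ stays near $p$ until it reaches a small fixed depth. There $\partial_v^kf$ is bounded. Integrating \eqref{E:along} along the trajectory, we get $|\partial_v^kf|\lesssim r^{a+c/2-k}$ near $p$. Finitely many choices of $v$ give the same bound for $\nabla^kf$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[The proof of Theorem~\ref{T:main}]
By Proposition~\ref{P:holder}, $f$ is of class $\mathcal C^c$ up to $\Sigma$. By Lemma~\ref{L:gain} and induction, it is of class $\mathcal C^\infty$ up to $\Sigma$. Lemma~\ref{L:weight}, with $b>1$, shows that $Y$ is locally bounded there. So $f'$ is invertible at each point of $\Sigma$.

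Let $p$ be a cluster value of $F$ at $q$. Then $p\in\Sigma$ and $f(p)=q$. By the inverse function theorem, $f$ maps a neighbourhood of $p$ in $\clos\OM_2$ diffeomorphically onto a neighbourhood of $q$ in $\clos\OM_1$. Since $f$ is injective on $\OM_2$, the inverse of this diffeomorphism extends $F$.
\end{proof}

\begin{proof}[The proof of Corollary~\ref{C:global}]
In $(a)$, Theorem~\ref{T:main} extends $F$ to a local diffeomorphism $\clos\OM_1\to\clos\OM_2$. It is onto by compactness. It is injective because it is an open map that is injective on $\OM_1$. Its Taylor series at a boundary point is holomorphic and invertible, so it preserves the type.

In $(b)$, the theorem shows that $w\to q$ in $\OM_1$ if and only if $F(w)\to F(q)$ in $\OM_2$. The assertion follows because $F$ preserves the Kobayashi distance.
\end{proof}

\section{Examples}\label{S:examples}

Let $\phi$ be a smooth real function on $\D$ that equals $-\log(1-|z|^2)$ near $\bdy\D$. The domain
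\[
\OM_\phi=\{(z,w)\in\D\times\C:|w|^2<e^{-\phi(z)}\}
\]
is smoothly bounded and coincides with the unit ball near $\{|z|=1\}$. A boundary point $(z,w)$ with $|z|<1$ is of finite type exactly when $\Delta\phi$ does not vanish to infinite order at $z$. The Levi form there has the sign of $\Delta\phi(z)$.

\begin{example}
Suppose that $\Delta\phi$ is negative somewhere and is nowhere flat; $\phi$ need not be real-analytic. Then $\OM_\phi$ is not pseudoconvex. Its Kobayashi distance is therefore incomplete, and the extension theorem of \cite{CM} does not apply. By Corollary~\ref{C:global}, every biholomorphism from $\OM_\phi$ onto any smoothly bounded domain extends to a diffeomorphism of the closures and preserves all horospheres.
\end{example}

\begin{example}
Suppose instead that $\Delta\phi$ changes sign and also vanishes on a small disc. Then $\bdy\OM_\phi$ has strongly pseudoconvex, strongly pseudoconcave and Levi flat open pieces. Theorem~\ref{T:main} still gives smooth extension at every boundary point over which $\Delta\phi$ is not flat. This includes the points of finite order at which the Levi form changes sign.
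\end{example}

\begin{thebibliography}{99}

\bibitem{Abate} M. Abate, \emph{Horospheres and iterates of holomorphic maps}, Math. Z. \textbf{198} (1988), 225--238.

\bibitem{Barrett} D. E. Barrett, \emph{Irregularity of the Bergman projection on a smooth bounded domain in $\C^2$}, Ann. of Math. \textbf{119} (1984), 431--436.

\bibitem{Bell81} S. Bell, \emph{Biholomorphic mappings and the $\bar\partial$-problem}, Ann. of Math. \textbf{114} (1981), 103--113.

\bibitem{Bell84} S. Bell, \emph{Local boundary behavior of proper holomorphic mappings}, Proc. Sympos. Pure Math. \textbf{41} (1984), 1--7.

\bibitem{Bell88} S. Bell, \emph{Local regularity of CR homeomorphisms}, Duke Math. J. \textbf{57} (1988), 295--300.

\bibitem{BC88} S. Bell and D. Catlin, \emph{Regularity of CR mappings}, Math. Z. \textbf{199} (1988), 357--368.

\bibitem{BL} S. Bell and E. Ligocka, \emph{A simplification and extension of Fefferman's theorem on biholomorphic mappings}, Invent. Math. \textbf{57} (1980), 283--289.

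\bibitem{Catlin} D. Catlin, \emph{Subelliptic estimates for the $\bar\partial$-Neumann problem on pseudoconvex domains}, Ann. of Math. \textbf{126} (1987), 131--191.

\bibitem{CM} V. S. Chandel and N. Mandal, \emph{Geometry of horospheres in Kobayashi hyperbolic domains}, arXiv preprint, 2024.

\bibitem{DAngelo} J. P. D'Angelo, \emph{Real hypersurfaces, orders of contact, and applications}, Ann. of Math. \textbf{115} (1982), 615--637.

\bibitem{DF77} K. Diederich and J. E. Forn{\ae}ss, \emph{Pseudoconvex domains: bounded strictly plurisubharmonic exhaustion functions}, Invent. Math. \textbf{39} (1977), 129--141.

\bibitem{DF79} K. Diederich and J. E. Forn{\ae}ss, \emph{Proper holomorphic maps onto pseudoconvex domains with real-analytic boundary}, Ann. of Math. \textbf{110} (1979), 575--592.

\bibitem{DP95} K. Diederich and S. Pinchuk, \emph{Proper holomorphic maps in dimension $2$ extend}, Indiana Univ. Math. J. \textbf{44} (1995), 1089--1126.

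\bibitem{DP03} K. Diederich and S. Pinchuk, \emph{Regularity of continuous CR maps in arbitrary dimension}, Michigan Math. J. \textbf{51} (2003), 111--140.

\bibitem{Edigarian} A. Edigarian, \emph{Non-comparable invariant metrics and failure of Gromov hyperbolicity on a real-analytic pseudoconvex domain}, arXiv:2610.36124.

\bibitem{Fefferman} C. Fefferman, \emph{The Bergman kernel and biholomorphic mappings of pseudoconvex domains}, Invent. Math. \textbf{26} (1974), 1--65.

\bibitem{Freeman} M. Freeman, \emph{Local complex foliation of real submanifolds}, Math. Ann. \textbf{209} (1974), 1--30.

\bibitem{Hormander} L. H\"ormander, \emph{An Introduction to Complex Analysis in Several Variables}, 3rd ed., North-Holland, 1990.

\bibitem{Kohn} J. J. Kohn, \emph{Global regularity for $\bar\partial$ on weakly pseudo-convex manifolds}, Trans. Amer. Math. Soc. \textbf{181} (1973), 273--292.

\bibitem{Lempert81} L. Lempert, \emph{La m\'etrique de Kobayashi et la repr\'esentation des domaines sur la boule}, Bull. Soc. Math. France \textbf{109} (1981), 427--474.

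\bibitem{Lempert86} L. Lempert, \emph{On the boundary behavior of holomorphic mappings}, in: Contributions to Several Complex Variables, Aspects Math. E9, Vieweg, 1986, 193--215.

\bibitem{NWY} L. Nirenberg, S. Webster and P. Yang, \emph{Local boundary regularity of holomorphic mappings}, Comm. Pure Appl. Math. \textbf{33} (1980), 305--338.

\bibitem{PSS} S. Pinchuk, R. Shafikov and A. Sukhov, \emph{Some aspects of holomorphic mappings: a survey}, arXiv:1703.07243.

\bibitem{Range} R. M. Range, \emph{The Carath\'eodory metric and holomorphic maps on a class of weakly pseudoconvex domains}, Pacific J. Math. \textbf{78} (1978), 173--189.

\bibitem{Shafikov} R. Shafikov, \emph{On boundary regularity of proper holomorphic mappings}, Math. Z. \textbf{242} (2002), 517--528.

\end{thebibliography}
\end{document}
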